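\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Inv}{\mathrm{Inv}}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}

\title[Isolated invariant sets]{Isolated invariant sets: closed 1-forms and the local Weinstein conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a $C^\infty$ Hamiltonian diffeomorphism of a surface, and a $C^\infty$ Reeb flow in dimension three, each having a nonempty compact isolated invariant set with no periodic orbit. This disproves two conjectures of Hryniewicz and Le Calvez. The diffeomorphism can be arbitrarily close to the identity, and the flow can be that of a strictly convex energy surface in $\R^4$. Like Kvalheim and Bloch, we sort periodic orbits by the integral of a closed 1-form which is positive along the motion. We arrange that this integral is the period of a periodic orbit of a renormalized system of the same kind, so that periodic orbits are excluded by infinite descent.
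\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns Hamiltonian diffeomorphisms of surfaces, and the flow on a three-manifold of the Reeb vector field $X$ of a contact form $\lambda$, which is defined by
\begin{equation}
d\lambda(X,\cdot)=0,\qquad \lambda(X)=1.
\end{equation}
All objects are $C^\infty$. We give (i) a renormalization scheme which eliminates periodic orbits while retaining a bounded orbit, and (ii) counterexamples, built with this scheme, to a local form of the Weinstein conjecture.

\begin{Def}[Isolated invariant set]
For a diffeomorphism or a flow, let $\Inv(N)$ be the set of points whose full orbit lies in $N$. A compact invariant set $\Gamma$ is \emph{isolated} if $\Gamma=\Inv(N)$ for some compact neighborhood $N$ of $\Gamma$. It is \emph{aperiodic} if it is nonempty and contains no periodic orbit.
\end{Def}

Taubes \cite{Ta} proved that every Reeb flow on a closed three-manifold has a periodic orbit. Hryniewicz and Le Calvez conjectured that the same holds in every isolated invariant set \cite[Conj.~1.1, 1.5]{HL}.

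\begin{Conj}[Local 3D Weinstein conjecture]\label{conj:reeb}
A smooth Reeb flow on a three-manifold has no aperiodic isolated invariant set.
\end{Conj}

\begin{Conj}\label{conj:map}
A smooth Hamiltonian diffeomorphism of a surface has no aperiodic isolated invariant set.
\end{Conj}

\subsection{Discussion of related results}\label{sec:related}

Conjecture~\ref{conj:reeb} holds when the invariant set is a smoothly embedded torus \cite[Thm~1.2]{HL}. Periodic orbits can also be forced by the Conley index \cite{MMM}. Moreover, a contact form on $\R^3$ which is standard at infinity cannot trap an orbit without having a periodic one \cite{EH}, although this is possible in higher dimensions \cite{GRZ}.

Aperiodic isolated sets occur in the plugs of Schweitzer \cite{Sc} and K.~Kuperberg \cite{KK}, which do not preserve volume. The closest conservative examples are the $C^1$ vector field of G.~Kuperberg \cite{GK} and the $C^2$ Hamiltonian of Ginzburg and G\"urel \cite{GG}. Both rest on Denjoy's circle map, and neither is smooth.

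One feature of our construction resembles an idea of Kvalheim and Bloch \cite{KB}. Given a closed 1-form $\beta$ with $\beta(X)>0$, they sort periodic orbits $\gamma$ by their class $\ell=\int_\gamma\beta$. On a compact set the class controls the period, so periodic orbits can be followed one class at a time, and none is lost through unbounded period. They use this to prove existence. In our limiting construction of an aperiodic set, we instead remove the classes one after another, while keeping orbits of ever larger class.

We do this as follows. A small perturbation of a model map makes the angular form $dx$ of an annulus positive along the underlying flow. We choose the perturbation so that a periodic orbit of period $n$ and class $\ell=\int dx$ determines a periodic orbit of period $\ell\le n/2$ of a new copy of the model. The new copy has its own angular form, and the procedure repeats.

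Passing to a limit of periodic approximations goes back to Anosov and Katok \cite{AK}. That maps near the identity can have nearly arbitrary return maps is due to Turaev \cite{Tu}. Berger, Gourmelon and Helfter \cite{BGH} obtained exact return maps for general diffeomorphisms, by concatenating local perturbations and taking commutators. We borrow that strategy. We need an area-preserving version which also controls all orbits \emph{outside} the renormalization domain, and we prove it from scratch.

\subsection{Main results}\label{sec:main}

\begin{Th}[Aperiodic isolated sets for Hamiltonian maps]\label{th:map}
Let $D$ be an open disk in a symplectic surface. Every $C^\infty$ neighborhood of the identity contains a Hamiltonian diffeomorphism, compactly supported in $D$, which has an aperiodic isolated invariant set.
\end{Th}

\begin{Th}[Aperiodic isolated sets for Reeb flows]\label{th:reeb}
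Every cooriented contact structure on a closed three-manifold has a contact form whose Reeb flow has an aperiodic isolated invariant set. On $S^3$ there are such forms arbitrarily $C^\infty$-close to the round one. In particular, such sets occur on smooth strictly convex energy surfaces in $\R^4$.
\end{Th}

\begin{Rem}
Thus Conjectures~\ref{conj:reeb} and \ref{conj:map} are false, and Conjecture~\ref{conj:reeb} is not rescued by tightness or convexity. The construction uses cutoff functions throughout and says nothing about the real-analytic case.
\end{Rem}

\subsection{Outline}
In \S\ref{sec:returns} we introduce the model and show how to prescribe its return map exactly. In \S\ref{sec:removal} we carry out the descent. The two theorems are proved in \S\ref{sec:examples}. Appendix~\ref{app} contains a splitting lemma for Hamiltonian flows.

\section{Prescribed return maps}\label{sec:returns}

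\subsection{The model}\label{sec:model}

Let $\T=\R/\Z$, and give $\A=\T\times\R$ the area form $dx\wedge dy$. The flow $\phi_G^t$ of a Hamiltonian $G$ solves $\dot x=\partial_yG$, $\dot y=-\partial_xG$. We write $[f,g]=f^{-1}g^{-1}fg$. A \emph{shear} is a map $(x,y)\mapsto(x+h(y),y)$. Let $\cL$ be the space of finite sums of products $A(y)B(x)$ with $A\in C_c^\infty(\R)$ and $B\in C^\infty(\T)$.

Put $c=1/100$, $I=(-\frac1{10},\frac1{10})\subset\T$ and $J=[0.45,0.55]\subset\T$. Fix a small $a>0$ and smooth functions with the following properties:
\begin{itemize}
\item $v\colon\T\to[0,1]$, with $v=1$ on $I$, $v\le c$ off $(-\frac18,\frac18)$, and $v^{-1}(0)=J$;
\item $k\in C_c^\infty(-1,1)$, with $k(y)=y$ on $[-a,a]$ and $-c/2\le k'\le1$;
\item $\bar k\in C_c^\infty(-2,2)$, with $\bar k(y)=y$ on $[-1,1]$.
\end{itemize}
The model Hamiltonian and the model map are
\[
H(x,y)=c\,(y-k(y))+v(x)k(y),\qquad \Phi=\phi_H^1 .
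\]
Then $H=v(x)y$ for $|y|\le a$ and $H=cy$ for $|y|\ge1$. In particular $\Phi$ fixes $J\times[-a,a]$ pointwise. Moreover $\min(c/2,v)\le\partial_yH\le1$, and $\partial_yH\le 2c$ for $x\notin(-\frac18,\frac18)$.

Let $\delta\in(0,1]$. Let $u\ge0$ be a small function on $\T$ which is supported in $(0.4,0.6)$ and positive on $J$. Set
\[
E=\delta H+u(x)\bar k(y),\qquad \Phi_u=\phi_E^1 .
\]
For small $u$ we have $0<\partial_yE\le1$, and $\partial_yE\le\frac1{25}$ for $x\notin(-\frac18,\frac18)$. So $dx$ is positive on the flow of $E$, and each level of $E$ is a closed orbit.

We say that a point lies \emph{over} a subset of $\T$ if its $x$-coordinate belongs to that subset. For a point not over $J$, let $s$ be the signed flow time from the line $x=0$, measured without crossing $J$. Then $ds\wedge dE=dx\wedge dy$, and $\Phi_u$ adds $1$ to $s$. The strip $-2\le s\le4$ lies in $|x|<0.3$.

Given a scale $\eta>0$, the \emph{label} of such a point is
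\[
(s\bmod1,\;E/\eta)\in\A .
\]
A \emph{run} of an orbit is a maximal segment which is not over $J$. For $\Phi_u$, the label is constant along each run.

\begin{Prop}[Prescribed returns]\label{prop:returns}
Let $\delta\in(0,1]$, $r\ge1$ and $\epsilon>0$. Let $\Psi$ be a finite composition of time-one maps of elements of $\cL$, and choose $R\ge5$ with $\Psi$ supported in $\{|y|\le R\}$. Then there are $\eta\in(0,\epsilon)$, a function $u$ as above, and an area-preserving diffeomorphism $U$ supported in the interior of $J\times[-a,a]$, such that:
\begin{enumerate}
\item $\|u\|_{C^{r+1}}<\epsilon$, and $U$ is $\epsilon$-close to the identity in $C^r$;
\item every orbit of $\Phi_uU$ crosses $J$ from left to right again and again;
\item if a run has label $z$, the next run has label $S\Psi(z)$, where $S$ is a shear equal to the identity on $\{|y|\le R\}$.
\end{enumerate}
\end{Prop}

The important point is that (3) is exact and holds on every level. The proof occupies the rest of this section. We fix $q=r+1$.

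\subsection{Words}\label{sec:words}

Here we use coordinates $(\theta,E)$ on $\T\times\R$. For a map $\psi$ of $\A$, let $\psi^\eta$ be its conjugate by $(x,y)\mapsto(\theta,E)=(x,\eta y)$. If $G$ generates $\psi$, then $\eta G(\theta,E/\eta)$ generates $\psi^\eta$.

\begin{Def}[Moves and words]
A \emph{move} $(G,u)$ consists of a \emph{speed} $u\in(0,1)$ and a Hamiltonian $G_t(\theta,E)$, $t\in[0,1]$, supported in $\{|E|\le au/2\}$. Its \emph{cost} is
\[
u+\max_{i+j\le q}\;u^{j-i}\sup|\partial_\theta^i\partial_E^jG_t| .
\]
A \emph{word} is a sequence of moves $(G^1,u_1),\dots,(G^n,u_n)$. Let $\psi_i$ be the time-one map of $G^i$. The word \emph{realizes} a map $\psi$ if the following holds. Whenever $S_1,\dots,S_{n-1}$ are shears with $S_i=\id$ on $\{|E|\le a\min(u_i,u_{i+1})\}$, we have
\[
\psi_nS_{n-1}\psi_{n-1}\cdots S_1\psi_1=S\psi
\]
for some shear $S$ which is the identity on $\{|E|\le a\min_iu_i\}$.
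\end{Def}

The shears $S_i$ will account for orbits which pass above or below the rectangle $J\times[-a,a]$. We cannot control their travel times.

\begin{Lem}\label{lem:concat}
Let finitely many words, with all speeds at least $u_0$, realize maps supported in $\{|E|\le au_0\}$. Then their concatenation realizes the composition of these maps.
\end{Lem}

\begin{proof}
Consider the shears produced by the individual words and those inserted between consecutive words. They are all the identity on $\{|E|\le au'\}$, where $u'\ge u_0$ is the least speed. So they commute with the realized maps and can be collected on the left.
\end{proof}

Put $\mu=1+\frac1{2q}$, and choose $N\ge2$ with $\mu^{-N}\le\frac1{2q}$. Define
\[
\kappa_j=\mu^{j-N},\qquad\eta_j=\eta^{\kappa_j}\quad(0\le j\le N),\qquad\Lambda=8/a,\qquad u_*=\Lambda\eta_{N-1}.
\]
As $\eta\to0$ we have $\eta_0\gg\eta_1\gg\dots\gg\eta_N=\eta$. The exponent $\kappa_0$ depends only on $q$.

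\begin{Lem}\label{lem:localize}
Let $A\in C_c^\infty(\R)$ and $B\in C^\infty(\T)$. There is $C>0$ such that the following holds for all small $\eta$ and all $t,t'\in[-1,1]$. The maps $(\phi_A^t)^\eta$ and $[\phi_A^t,\phi_B^{t'}]^\eta$, and their inverses, are realized by words of at most $C$ moves, with least speed $u_*$ and all costs at most $C\eta^{\kappa_0/2}$.
\end{Lem}

\begin{proof}
We begin with a cost estimate. Let $1\le j\le N$, and let $\hat A$ range over a bounded family in $C_c^\infty(\R)$. For small $\eta$, the pair
\begin{equation}\label{eq:shear-move}
\bigl(\eta_j\hat A(E/\eta_j),\ \Lambda\eta_{j-1}\bigr)
\end{equation}
is a move of cost $O\bigl(\eta_{j-1}+\eta_j(\eta_{j-1}/\eta_j)^q\bigr)$. This is $O(\eta^{\kappa_0/2})$, because
\[
\kappa_j-q(\kappa_j-\kappa_{j-1})=\kappa_j-\kappa_{j-1}/2\ge\kappa_0/2 .
\]
The case $j=N$ proves the assertion about $\phi_A^t$.

For the commutator we may assume that $B$ has mean zero. Let $\alpha$ be the golden mean. Since $\alpha$ is Diophantine, Fourier series give smooth functions $B_0,\dots,B_{N-1}$ with
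\[
B_{N-1}=B,\qquad B_j(\theta)=B_{j-1}(\theta)-B_{j-1}(\theta+\alpha).
\]
Let $V_j(\theta,E)=(\theta,E-\eta t'B_j'(\theta))$, so that $V_{N-1}=(\phi_B^{t'})^\eta$. We construct maps $\zeta_0,\dots,\zeta_{N-1}$ such that:
\begin{itemize}
\item $\zeta_j$ is supported in $\{|E|\le4\eta_j\}$ and equals $V_j$ on $\{|E|\le\eta_j\}$;
\item $\zeta_j^{\pm1}$ are realized by words of bounded length, with speeds at least $\Lambda\eta_j$ and costs $O(\eta^{\kappa_0/2})$.
\end{itemize}

Fix $\chi\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$. Let $\zeta_0$ be the time-one map of $\eta t'\chi(E/\eta_0)B_0(\theta)$, taken with speed $\Lambda\eta_0$. This move costs $O(\eta_0+\eta\eta_0^{-q})=O(\eta^{\kappa_0/2})$. Changing the sign of the Hamiltonian gives $\zeta_0^{-1}$.

For $1\le j\le N-1$, let $T_j$ be the time-one map of \eqref{eq:shear-move} with $\hat A(z)=\alpha z\chi(z)$. It is supported in $\{|E|\le3\eta_j\}$ and is the rotation by $\alpha$ on $\{|E|\le2\eta_j\}$. Put $\zeta_j=[T_j,\zeta_{j-1}]$. By Lemma~\ref{lem:concat} with $u_0=\Lambda\eta_{j-1}$, both $\zeta_j$ and its inverse are realized by words of the required kind.

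The conjugate $\zeta_{j-1}^{-1}T_j\zeta_{j-1}$ depends only on the restriction of $\zeta_{j-1}^{-1}$ to the support of $T_j$. There $\zeta_{j-1}^{-1}=V_{j-1}^{-1}$. Hence
\[
\zeta_j=[T_j,V_{j-1}]
\]
on the whole annulus. Since $V_{j-1}$ changes $E$ by $O(\eta)=o(\eta_j)$, this map is supported in $\{|E|\le4\eta_j\}$. On $\{|E|\le\eta_j\}$ it changes $E$ by $-\eta t'(B_{j-1}'(\theta)-B_{j-1}'(\theta+\alpha))$ and fixes $\theta$, so it equals $V_j$. This completes the induction.

Finally let $T_N=(\phi_A^t)^\eta$. The same argument gives
\[
[T_N,\zeta_{N-1}]=[T_N,V_{N-1}]=[\phi_A^t,\phi_B^{t'}]^\eta,
\]
and Lemma~\ref{lem:concat} applies with $u_0=u_*$.
\end{proof}

\begin{Lem}\label{lem:word}
Let $\Psi$ be as in Proposition~\ref{prop:returns}. There are $L,C>0$ such that, for all large integers $m$ and $\eta=m^{-L}$, the map $\Psi^\eta$ is realized by a word of at most $Cm$ moves, with least speed $u_*$ and all costs at most $Cm^{-q-3}$.
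\end{Lem}

\begin{proof}
Since $u_*/\eta\to\infty$, Lemma~\ref{lem:concat} reduces us to the case $\Psi=\phi_K^1$ with $K\in\cL$. Choose $L$ with $L\kappa_0/2\ge q+3$. Then choose an integer $M\ge3(Lq+q+3)$, and put $\sigma=m^{-1/3}$.

By Lemma~\ref{lem:split} in the appendix,
\[
\phi_K^1=(\phi_K^{\sigma^3})^m=(X_\sigma P_\sigma)^m .
\]
Here $X_\sigma$ is a product of a fixed number of the maps treated in Lemma~\ref{lem:localize}, with $A$ and $B$ taken from a fixed finite list. The map $P_\sigma$ is the time-one map of a Hamiltonian of $C^q$ norm $O(\sigma^M)$. All supports lie in a compact set independent of $m$.

The factors of $X_\sigma^\eta$ are realized with costs $O(\eta^{\kappa_0/2})=O(m^{-q-3})$. We realize $P_\sigma^\eta$ by a single move of speed $u_*$. As $\eta\le u_*\le1$, its cost is
\[
O(u_*+\eta^{1-q}\sigma^M)=O(m^{-q-3}).
\]
All these maps are supported in $\{|E|\le C\eta\}$, so Lemma~\ref{lem:concat} applies.
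\end{proof}

\subsection{Inserting a word}

\begin{proof}[Proof of Proposition~\ref{prop:returns}]
Take the word $(G^i,u_i)_{i=1}^n$ of Lemma~\ref{lem:word}, with $m$ large, and let $\psi_i$ be the time-one map of $G^i$. Divide $[0.45,0.5]$ into $2n+1$ intervals of equal length $d$, and let $Z_i$ be the $2i$-th of them. Then $1/d=O(m)$.

Choose $u$ equal to $u_i$ on $Z_i$, monotone on each of the other $n+1$ intervals, and equal to $u_*$ on the rest of $[0.42,0.58]$. Cut it off outside $[0.42,0.58]$ with a fixed function. We can arrange
\[
\|u\|_{C^q}=O(d^{-q}m^{-q-3})=O(m^{-3}),\qquad \delta v+u\ge u_* .
\]
Let $\xi(x)=\int_0^x(\delta v+u)^{-1}$ for $0\le x\le1$. Adding to $u$ a multiple, at most $u_*$, of a fixed bump function in $(0.51,0.55)$ moves $\xi(1)$ through an interval of length comparable to $1/u_*$. So we may assume $\xi(1)\in\Z$.

On $Z_i\times[-a,a]$ we have $E=u_iy$. We use the area-preserving affine coordinates $(\theta,E)=(\xi(x),u_iy)$, extended to the plane. Away from the right end of this rectangle, $\Phi_u$ is the translation $f(\theta,E)=(\theta+1,E)$.

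Let $\rho_i(x)$ be a cutoff which is $0$ up to one third of $Z_i$ and $1$ from two thirds on. Let $C_i$ be the time-one map of $\rho_i(x)G^i_t(\theta,E)$. By the definition of cost, this Hamiltonian has $C^q$ norm $O(d^{-q}m^{-q-3})=O(m^{-3})$ in the coordinates $(x,y)$. So $C_i$ is $O(m^{-3})$-close to the identity in $C^r$, and both $C_i$ and $f$ move points by $o(d)$.

The map $C_i$ is the identity over the first quarter of $Z_i$ and for $|y|\ge a/2$. Over the last quarter it is a lift of $\psi_i$, which commutes with $f$. Therefore
\[
U_i=f^{-1}C_ifC_i^{-1}
\]
is supported in the interior of $Z_i\times[-a,a]$. Let $U$ be the product of the $U_i$. Then (1) holds for large $m$.

In $Z_i\times[-a,a]$, away from the right end, $\Phi_uU=C_ifC_i^{-1}$. An orbit there has the form $C_i(f^jz)$. So it crosses $Z_i$, and the crossing transforms $(\theta\bmod1,E)$ by $\psi_i$. Off the support of $U$ the map is $\Phi_u$, which increases $x$. This proves (2).

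To prove (3), continue the time coordinate $s$ from $x=0$ to the right, across $J$. Let $x_i$ be the left endpoint of $Z_i$. Let $\tau_i(E)+\xi(x_i)$ be the time at which the level $E$ reaches $x_i$, and let $\tau(E)$ be the period of this level. Then $\theta=s-\tau_i(E)$ on $Z_i\times[-a,a]$. Use this formula to define $\theta$ over $Z_i$ on all levels. Levels with $|E|>au_i/2$ miss the support of $U_i$ and are fixed by $\psi_i$. Hence the pair $(s\bmod1,E)$ changes from one run to the next by
\[
S_n\psi_nS_{n-1}\cdots S_1\psi_1S_0 ,
\]
where $S_0$, $S_i$ ($0<i<n$) and $S_n$ are the shears by $-\tau_1$, $\tau_i-\tau_{i+1}$ and $\tau_n-\tau$, respectively.

A level with $|E|\le a\min(u_i,u_{i+1})$ stays in $\{|y|\le a\}$ from $Z_i$ to $Z_{i+1}$. In that region $\dot x=\delta v+u$, so $\tau_i=\tau_{i+1}$ on this level. Likewise, if $|E|\le au_*$, then all $\tau_i$ vanish and $\tau=\xi(1)\in\Z$. The word realizes $\Psi^\eta$, and $R\eta<au_*$. So the displayed product equals $\Psi^\eta$ followed by a shear which is the identity on $\{|E|\le au_*\}$. Rescaling by $\eta$ gives (3).
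\end{proof}

\section{Removal of periodic orbits}\label{sec:removal}

In this section $\delta=1$. Put
\[
W=\T\times[-4,4],\qquad\Delta=(0,1)\times(-4,4)\subset W,
\]
\[
I_0=[-\tfrac1{20},\tfrac1{20}],\qquad I_1=[-\tfrac1{40},\tfrac1{40}].
\]
Let $\cD$ be the group of area-preserving diffeomorphisms with compact support in $\Delta$. Fix $\hat H\in\cL$ which equals $H$ on $W$ and depends only on $y$ for $|y|\ge1$. Then $\hat\Phi=\phi_{\hat H}^1$ equals $\Phi$ on $W$ and preserves $y$ where $|y|\ge1$.

\subsection{Chains}

Our final map will combine $\Phi$ with a downward push. The push changes under renormalization, so we treat all possible pushes at once.

\begin{Def}[Drops, chains and free orbits]\label{def:chain}
For $p=(x,y)$ and $p'=(x',y')$ in $W$, write $p\searrow p'$, and call this a \emph{drop}, if $x'\notin I_1$ and one of the following holds:
\begin{enumerate}
\item[(a)] $y,y'\in[-3,3]$, $x'=x\notin I_0$, $y'\le y$, and $y'=y$ unless $x\in I$;
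\item[(b)] $y'<y$, and at least one of $y,y'$ lies outside $[-3,3]$.
\end{enumerate}
Let $Q\in\cD$. A \emph{$Q$-chain of period $n\ge1$} consists of points $p_j,p_j'\in W$, $j\in\Z/n\Z$, with
\[
p_j\searrow p_j',\qquad p_{j+1}=\Phi Q(p_j').
\]
A \emph{free orbit} of $Q$ is a forward orbit of $\Phi Q$ contained in the rectangle $N_0=[\frac1{10},\frac9{10}]\times[-3,3]$.
\end{Def}

The identity has free orbits, namely the fixed points in $J\times[-a,a]$.

Let $\iota\colon[0,1]\times[-4,4]\to\Delta$ be a smooth embedding which multiplies area by a constant. For $Q\in\cD$, let $\iota_*Q\in\cD$ denote $\iota Q\iota^{-1}$ extended by the identity.

\subsection{Renormalization}

\begin{Prop}[Descent]\label{prop:descent}
Given $r\ge1$ and $\epsilon>0$, there are $Q_1\in\cD$, $\epsilon$-close to the identity in $C^r$, and an embedding $\iota$ as above, with the following property. For every $Q'\in\cD$, the map $Q=Q_1\circ\iota_*Q'$ satisfies:
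\begin{enumerate}
\item if $Q'$ has a free orbit, so does $Q$;
\item if there is a $Q$-chain of period $n$, there is a $Q'$-chain of period at most $n/2$.
\end{enumerate}
\end{Prop}

\begin{proof}
Apply Proposition~\ref{prop:returns} with $\Psi=\hat\Phi$ to obtain $\eta$, $u$ and $U$, with $4\eta<\min(a,c)$. Note that $E=cy$ for $|y|\ge2$, so $\{|y|\le3\}=\{|E|\le3c\}$. Over $I$, on the levels $|E|\le4\eta$, we have $(s,E)=(x,y)$.

In the coordinates $(s,E)$ define $\iota(x,y)=(2+x,\eta y)$. Choose smooth functions $\chi\ge0$ and $b$ such that:
\begin{itemize}
\item $\chi(E)>0$ exactly when $3\eta<|E|<7c/2$;
\item $b(s)$ is supported in $[\frac1{100},\frac32]$, and $b'>0$ on $(\frac1{50},\frac32)$.
\end{itemize}
Let $M$ be the time-one map of $\epsilon'\chi(E)b(s)$. We take $\epsilon'>0$ so small that $s$ varies by less than $\frac1{200}$ along its trajectories, and that $M$ is as close to the identity as we need.

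Along these trajectories $\dot E=-\epsilon'\chi(E)b'(s)$. Since $\partial_yE\le1$, a point with $s>0$ which is not over $I_1$ has $s>\frac1{40}$. Consequently:
\begin{enumerate}
\item[(M1)] $M$ does not increase $E$ at points which are not over $I_1$;
\item[(M2)] $M$ strictly decreases $E$ where $s\in[\frac14,\frac43]$ and $3\eta<|E|\le3c$;
\item[(M3)] $M$ fixes $\{|E|\le3\eta\}$ pointwise and preserves each side of this band.
\end{enumerate}

Put $Q_1=\Phi^{-1}\Phi_uUM$. The map $\Phi^{-1}\Phi_u$ is supported in $[0.36,0.6]\times[-2,2]$. So $Q_1\in\cD$, and $Q_1$ can be made $\epsilon$-close to the identity in $C^r$. We have
\[
\Phi Q=\Phi_u\circ U\circ M\circ\iota_*Q',
\]
and the last three factors have disjoint supports. A run which arrives in the strip $2\le s<3$ has exactly one point there, and at that point $\iota_*Q'$ transforms its label by $Q'$.

\emph{Proof of (1).} Let $(z_j)$ be a free orbit of $Q'$, and start a run with label $z_0$. Since $z_0\in N_0$, the run has no point over $I$, and it is not affected by $M$. Its label becomes $Q'(z_0)\in W$, so the next run starts with label $\Phi Q'(z_0)=z_1$. Continuing in this way gives a forward orbit with no point over $I$. Its runs lie in $\{|E|\le3\eta\}$, and $\Phi_uU$ preserves $\{|y|\le3\}$. So it is a free orbit.

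\emph{Proof of (2).} Consider a $Q$-chain of period $n$. We proceed in three steps.

\emph{Step 1: all drops are of type (a).} Let $\hat y=y$ if $|y|>3$, and $\hat y=0$ otherwise. This function is preserved by $\Phi_u$, $U$, $\iota_*Q'$ and drops of type (a). It is a nondecreasing function of $E$, so by (M1) the map $M$ does not increase it at the points $p_j'$. Drops of type (b) decrease it strictly. Since the chain is periodic, there are none of these.

Hence the chain lies in $\{|E|\le3c\}$, and its drops move only points over $I$, vertically downward. In particular, the chain crosses $J$ as an orbit of $\Phi_uU$.

\emph{Step 2: off $J$ the chain lies in $\{|E|\le4\eta\}$.} Let $\hat E=E$ if $|E|>4\eta$, and $\hat E=0$ otherwise. This function is preserved by $\Phi_u$ and $\iota_*Q'$. It is not increased by $M$, nor by drops, because $\partial_yE>0$. By Proposition~\ref{prop:returns}(3), it has the same value just before and just after a crossing of $J$. So it is constant on the part of the chain which is not over $J$.

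Suppose this constant is nonzero. Then $E$ is constant on that part, all drops are trivial, and $\iota_*Q'$ does not move the chain. Along a run, $s$ increases at each step by an amount within $\frac1{200}$ of $1$. So the chain circles the annulus and has a point with $s\in[\frac14,\frac43]$. This contradicts (M2).

\emph{Step 3: the labels form a $Q'$-chain.} By Step 2, the drops preserve $s$, and the chain circles the annulus. Let $\ell\ge1$ be its number of runs per period, that is, its class with respect to $dx$. Each run has at least two points, so $\ell\le n/2$.

Let $z_i=(\theta,P)\in W$ be the initial label of the $i$-th run. Let $z_i'=(\theta',P')\in W$ be its label on arrival in the strip $2\le s<3$. Then $z_{i+1}=\Phi Q'(z_i')$ by Proposition~\ref{prop:returns}(3). It remains to check that $z_i\searrow z_i'$.

The run has a point over $I$ precisely when $\theta\in I$, and then it has only one, with $x=\theta$. Condition (a) for the drop at that point gives $\theta\notin I_0$. That drop changes the label to $(\theta,P_1)$ with $P_1\le P$. If $\theta\notin I$, put $P_1=P$.

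After this, $M$ acts on at most two points of the run, and it changes $\theta$ by less than $\frac1{100}$ in total. Hence $\theta'\notin I_1$. There are two cases.
\begin{itemize}
\item If $|P_1|\le3$, then $z_i'=(\theta,P_1)$ by (M3). So (a) holds if $P\le3$, and (b) holds if $P>3$.
\item If $|P_1|>3$, the run has a point with $s\in[\frac14,\frac43]$. By (M1)--(M3) we get $P'<P_1\le P$ and $|P'|>3$. So (b) holds.
\end{itemize}
Thus $(z_i,z_i')$ is a $Q'$-chain of period $\ell$.
\end{proof}

\subsection{Passage to the limit}

\begin{Prop}\label{prop:limit}
Every $C^\infty$ neighborhood of the identity contains a map $Q\in\cD$ which has a free orbit and admits no $Q$-chain of any period.
\end{Prop}

\begin{proof}
Fix $r$ and $\epsilon$. We choose pairs $(Q_n,\iota_n)$, $n\ge1$, one after another from Proposition~\ref{prop:descent}. Write $\mathcal R_n(Q')=Q_n\circ(\iota_n)_*Q'$, and set
\[
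Q^{j,n}=\mathcal R_j\mathcal R_{j+1}\cdots\mathcal R_n(\id)\quad(j\le n),\qquad Q^{n,n-1}=\id .
\]
The maps $Q^{j,n}$ and $Q^{j,n-1}$ are the images of $Q_n$ and of the identity under $\mathcal R_j\cdots\mathcal R_{n-1}$. This operator is continuous for the $C^{r+n}$ topology, and it is fixed before $Q_n$ is chosen. So we can choose $Q_n$ such that, for all $j\le n$, these two maps differ by less than $2^{-n}\epsilon$ in $C^{r+n}$, and so do their inverses.

For each $j$, the supports of the $Q^{j,n}$ lie in a fixed compact subset of $\Delta$. Hence $Q^{j,n}$ converges in $C^\infty$ to some $Q^j\in\cD$, and
\[
Q^j=\mathcal R_j(Q^{j+1}).
\]
Let $Q=Q^1$. It is $\epsilon$-close to the identity in $C^r$.

Each $Q^{1,n}$ has a free orbit, by Proposition~\ref{prop:descent}(1). Since $N_0$ is compact, so does $Q$. If there were a $Q$-chain of period $n$, Proposition~\ref{prop:descent}(2) would give a $Q^{j+1}$-chain of period at most $2^{-j}n$ for every $j$. This is impossible, as periods are positive integers.
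\end{proof}

\section{Examples}\label{sec:examples}

\subsection{A map of the annulus}

Let $N_1=[\frac1{30},\frac{29}{30}]\times[-4,4]$. We first define a push $V=\phi_{K_2}^1\phi_{K_1}^1$, with $K_1,K_2\in\cL$.

Choose $B\in C^\infty(\T)$ such that, on $[\frac1{30},\frac{29}{30}]$, its derivative is nonnegative, vanishes off $I$, and is at least $10$ on $I_0$. Put $K_1=\chi_1(y)B(x)$, where $\chi_1$ is a cutoff equal to $1$ on a long interval. Then $\phi_{K_1}^1(x,y)=(x,y-B'(x))$ on $N_1$.

Put $K_2=\chi_2(y)b_2(x)$, where $b_2\in C^\infty(\T)$ has $b_2'=1$ off $I_1$. Here $\chi_2\in C_c^\infty(\R)$ is nonnegative, vanishes on $[-3,3]$, and is positive for $3<|y|\le4$. We take $\chi_2$ so small that $x$ varies by less than $\frac1{200}$ along the time-one trajectories.

On $\phi^1_{K_1}(N_1)$ the second map does not increase $y$. It fixes the points with $|y|\le3$, and it strictly lowers those with $3<|y|\le4$. Comparing with Definition~\ref{def:chain}, we find:
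\begin{equation}\label{eq:push}
\text{for $p\in N_1$, either $V(p)$ lies below $W$, or $p\searrow V(p)$.}
\end{equation}
The first alternative occurs on the vertical sides and on the bottom side of $N_1$. Also $V=\id$ on $N_0$.

\begin{Lem}\label{lem:annulus}
Let $Q$ be as in Proposition~\ref{prop:limit}. Then $\Gamma=\Inv(N_1)$ is an aperiodic isolated invariant set of $F=\hat\Phi QV$.
\end{Lem}

\begin{proof}
A free orbit of $Q$ is a forward orbit of $F$ in $N_0$. Its $\omega$-limit set lies in $\Gamma$, so $\Gamma\neq\varnothing$.

The map $\hat\Phi Q$ preserves $W$ and each of its boundary circles. So $p\searrow V(p)$ for all $p\in\Gamma$, by \eqref{eq:push}. A periodic orbit in $\Gamma$ would therefore be a $Q$-chain, and there is none.

It also follows that $\Gamma$ misses the vertical sides and the bottom side of $N_1$. A drop never ends on the circle $y=4$, so $\Gamma=F(\Gamma)$ misses the top side as well. Thus $\Gamma$ lies in the interior of $N_1$.
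\end{proof}

\subsection{Maps near the identity}

\begin{proof}[Proof of Theorem~\ref{th:map}]
Fix $r$, and choose $\delta$ small. Apply Proposition~\ref{prop:returns} to $\Psi=V\hat\Phi$, with $\epsilon$ small. Define $\iota(x,y)=(2+x,\eta y)$ in the coordinates $(s,E)$. Only now choose $Q$ from Proposition~\ref{prop:limit}, so close to the identity that $\iota_*Q$ is $C^r$-close to the identity. Set
\[
f=\Phi_u\circ U\circ\iota_*Q .
\]
Near $W$, the initial labels of successive runs of $f$ evolve by $\Psi Q=VFV^{-1}$. By Lemma~\ref{lem:annulus}, this map has the aperiodic isolated invariant set $V(\Gamma)\subset W$.

Let $\hat\Gamma$ be the union of the orbits of $f$ whose runs have initial labels in $V(\Gamma)$. It is the union of finitely many iterates of its compact intersection with $\{-1\le s\le0\}$, so it is compact. A periodic orbit in $\hat\Gamma$ would give one in $V(\Gamma)$. If an orbit stays close enough to $\hat\Gamma$, then the labels of its points in $\{-1\le s\le0\}$ stay in an isolating neighborhood of $V(\Gamma)$. They then belong to $V(\Gamma)$, and the orbit lies in $\hat\Gamma$. So $\hat\Gamma$ is aperiodic and isolated.

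The set $\hat\Gamma$ lies in $\{|y|\le2\}$. Multiply $E$ by a fixed cutoff function of $y$ which equals $1$ on $[-3,3]$ and is supported in $(-5,5)$. This does not change $f$ near $\hat\Gamma$. It makes $f$ compactly supported in $\T\times(-5,5)$, and as $C^r$-close to the identity as we wish.

Finally, transport $f$ by a fixed embedding of $\T\times[-5,5]$ into $D$ which multiplies area by a constant, and extend it by the identity. A compactly supported area-preserving diffeomorphism of a disk is Hamiltonian.
\end{proof}

\subsection{Reeb flows}

We use the usual passage from disk maps to Reeb flows; compare \cite{ABHS}.

\begin{proof}[Proof of Theorem~\ref{th:reeb}]
Let $D\subset\R^2$ be an open round disk centered at the origin. Consider on $D\times\T$ the contact form
\[
\lambda_0=dt+\tfrac12(x\,dy-y\,dx).
\]
Every cooriented contact structure on a closed three-manifold has a contact form which equals $\lambda_0$ on such a solid torus, for $D$ small, around a transverse knot \cite[Ch.~2]{Ge}. The round form on the sphere of radius $\pi^{-1/2}$ in $\mathbb C^2$ pulls back to $\lambda_0$ under
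\[
(z,t)\mapsto e^{2\pi it}\bigl(\sqrt{1/\pi-|z|^2},\,z\bigr).
\]

Take $f$ from Theorem~\ref{th:map}, close to the identity. By the theory of generating functions \cite[Ch.~9--10]{MS}, it is the time-one map of a $C^\infty$-small, compactly supported Hamiltonian $G_t$, $t\in\T$. Replace $\lambda_0$ by
\[
\lambda=\lambda_0+G_t\,dt .
\]
This is a contact form, $C^\infty$-close to the original one. By Gray stability, its pullback by a diffeomorphism close to the identity defines the original contact structure.

The kernel of $d\lambda$ on $D\times\T$ is spanned by $\partial_t+X_{G_t}$. So the closed form $dt$ is positive on the Reeb field, and the return map to $\{t=0\}$ is $f$. The union of the Reeb orbits through the aperiodic isolated set of $f$ is therefore compact, aperiodic and isolated.

On $S^3$, the resulting form is the round form multiplied by a function $h$ which is $C^\infty$-close to $1$. Its Reeb flow is the characteristic flow on the hypersurface $\{\sqrt{h(z)}\,z\}\subset\mathbb C^2$, which is strictly convex.
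\end{proof}

\begin{thebibliography}{ABHS}

\bibitem[ABHS]{ABHS} A. Abbondandolo, B. Bramham, U. L. Hryniewicz and P. A. S. Salom\~ao, \emph{Sharp systolic inequalities for Reeb flows on the three-sphere}, Invent. Math. 211 (2018).

\bibitem[AK]{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trudy Moskov. Mat. Obshch. 23 (1970).

\bibitem[BGH]{BGH} P. Berger, N. Gourmelon and M. Helfter, \emph{Every diffeomorphism is a total renormalization of a close to identity map}, Invent. Math. (2025).

\bibitem[EH]{EH} Y. Eliashberg and H. Hofer, \emph{A Hamiltonian characterization of the three-ball}, Differential Integral Equations 7 (1994).

\bibitem[Ge]{Ge} H. Geiges, \emph{An introduction to contact topology}, Cambridge Univ. Press, 2008.

\bibitem[GRZ]{GRZ} H. Geiges, N. R\"ottgen and K. Zehmisch, \emph{Trapped Reeb orbits do not imply periodic ones}, Invent. Math. 198 (2014).

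\bibitem[GG]{GG} V. L. Ginzburg and B. Z. G\"urel, \emph{A $C^2$-smooth counterexample to the Hamiltonian Seifert conjecture in $\R^4$}, Ann. of Math. 158 (2003).

\bibitem[HL]{HL} U. L. Hryniewicz and P. Le Calvez, \emph{Local 3D Weinstein conjecture}, arXiv:2611.39584.

\bibitem[GKu]{GK} G. Kuperberg, \emph{A volume-preserving counterexample to the Seifert conjecture}, Comment. Math. Helv. 71 (1996).

\bibitem[KKu]{KK} K. Kuperberg, \emph{A smooth counterexample to the Seifert conjecture}, Ann. of Math. 140 (1994).

\bibitem[KB]{KB} M. D. Kvalheim and A. M. Bloch, \emph{Families of periodic orbits: closed 1-forms and global continuability}, arXiv:1906.03528.

\bibitem[MMM]{MMM} C. McCord, K. Mischaikow and M. Mrozek, \emph{Zeta functions, periodic trajectories, and the Conley index}, J. Differential Equations 121 (1995).

\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{Introduction to symplectic topology}, 3rd ed., Oxford Univ. Press, 2017.

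\bibitem[Sc]{Sc} P. A. Schweitzer, \emph{Counterexamples to the Seifert conjecture and opening closed leaves of foliations}, Ann. of Math. 100 (1974).

\bibitem[Su]{Su} M. Suzuki, \emph{Fractal decomposition of exponential operators with applications to many-body theories and Monte Carlo simulations}, Phys. Lett. A 146 (1990).

\bibitem[Ta]{Ta} C. H. Taubes, \emph{The Seiberg--Witten equations and the Weinstein conjecture}, Geom. Topol. 11 (2007).

\bibitem[Tu]{Tu} D. Turaev, \emph{Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps}, Nonlinearity 16 (2003).

\end{thebibliography}

\appendix
\section{Splitting of Hamiltonian flows}\label{app}

The lemma below is a variant of the high-order splitting methods of numerical analysis; compare \cite{Su}. Call a path $\sigma\mapsto X_\sigma$, $\sigma\in[0,1]$, \emph{elementary} if it is a finite product of paths
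\[
\phi_A^{\sigma^i},\qquad[\phi_A^{\sigma^i},\phi_B^{\sigma^j}]\qquad\bigl(A\in C_c^\infty(\R),\ B\in C^\infty(\T),\ i,j\ge1\bigr)
\]
and of their inverses. Here $A$ is regarded as a function of $y$, and $B$ as a function of $x$.

\begin{Lem}\label{lem:split}
Let $K\in\cL$ and $M,q\ge1$. There is an elementary path $X_\sigma$ such that $P_\sigma=X_\sigma^{-1}\phi_K^{\sigma^3}$ is the time-one map of a Hamiltonian of $C^q$ norm $O(\sigma^M)$, supported in a compact set independent of $\sigma$.
\end{Lem}

\begin{proof}
For a Hamiltonian path $f_\sigma$ with $f_0=\id$, let $Y^f_\sigma$ be its generating Hamiltonian. We have
\begin{equation}\label{eq:paths}
Y^{fg}=Y^f+Y^g\circ f^{-1},\qquad Y^{f^{-1}}=-Y^f\circ f,
\end{equation}
and $\partial_\sigma(G\circ f_\sigma)=\{G,Y^f_\sigma\}\circ f_\sigma$ for every fixed function $G$.

Let $\cL^+$ be defined like $\cL$, but without the support condition. It is closed under Poisson brackets. By these formulas, the paths for which all Taylor coefficients of $Y_\sigma$ at $\sigma=0$ lie in $\cL^+$ form a group. This group contains $\phi_K^{\sigma^3}$ and the elementary paths.

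Elementary paths have compactly supported Hamiltonians. Indeed, in a commutator the two terms coming from $B$ cancel for large $|y|$. Note also that a compactly supported element of $\cL^+$ belongs to $\cL$.

Say that a path has \emph{order $n$ and leading term $G$} if
\[
Y_\sigma=n\sigma^{n-1}G+O(\sigma^n),
\]
where $G=0$ is allowed. By \eqref{eq:paths}, leading terms of the same order add under composition and change sign under inversion. The commutator of paths of orders $n,n'$ and leading terms $G,G'$ has order $n+n'$ and leading term $\pm\{G,G'\}$.

We claim that, for every $n\ge3$, each $G\in\cL$ is the leading term of an elementary path of order $n$. By additivity there are two cases to consider. If $G=A(y)$, take $\phi_A^{\sigma^n}$. If $G=A(y)B(x)$ with $B$ of mean zero, take
\[
\bigl[\phi_{A_1}^{\sigma^{n-2}},\,[\phi_{A_2}^{\sigma},\phi_{B_0}^{\sigma}]\bigr],
\]
whose leading term is $\pm A_1'A_2'B_0''$. We solve $B_0''=\pm B$. We let $A_2'$ be $A$ minus a bump function of the same integral, supported away from the support of $A$. We let $A_1'$ equal $1$ on the support of $A$ and $0$ on the support of the bump, with total integral zero. Then $A_1,A_2$ can be taken compactly supported, and $A_1'A_2'=A$. This proves the claim.

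Start with $X=\id$, so that $P$ has order $3$. Suppose that $P$ has order $n\ge3$ and leading term $G$. Then $G\in\cL$. Choose an elementary path $X'$ of order $n$ with leading term $G$, and replace $X$ by $XX'$. This replaces $P$ by $(X')^{-1}P$, which has order $n+1$.

After finitely many steps, $Y^P_\sigma=O(\sigma^M)$ in $C^q$. The map $P_\sigma$ is the time-one map of the Hamiltonian $t\mapsto\sigma Y^P_{t\sigma}$.
\end{proof}

\end{document}
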